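# When is the double layer potential compact?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sets whose harmonic double layer potential (Neumann–Poincaré operator) is compact, with no a priori regularity or topological assumption. For a bounded set of finite perimeter, it is compact on $L^p$ if and only if the unit normal has vanishing mean oscillation. For a bounded measurable set in dimension at least three, it is compact on the energy space if and only if the boundary is Reifenberg flat with vanishing constant. Both criteria come with linear two-sided bounds for the essential norm. In the second case, the sum of the moduli of the first $N$ eigenvalues is comparable to the sum of the $N$ largest Jones $\beta$-numbers of the boundary.

## 1. Introduction

Let $d=n+1\ge2$, and let $\omega$ be the area of the unit sphere of $\mathbb R^d$. The double layer potential of a domain with outer normal $\nu$ and surface measure $\sigma$ is
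$$Kf(x)=\frac1\omega\,\mathrm{p.v.}\!\int\frac{\nu(y)\cdot(y-x)}{|y-x|^d}f(y)\,d\sigma(y).\tag{1}$$
Its compactness underlies Fredholm's solution of the Dirichlet problem and the discreteness of the spectrum in Poincaré's variational problem. Proving compactness for a wide class of domains is the motivating application of Villarroya's $Tb$ theorem [V]. This paper finds the exact class. The proofs do not use [V].

### 1.1. Previous results

**On $L^p$.** Compactness was proved for $C^1$ domains by Fabes, Jodeit and Rivière [FJR], and for graphs with gradient in VMO by Hofmann [H]. Hofmann, Mitrea and Taylor [HMT] proved it for *regular SKT domains*: those that are vanishing Reifenberg flat, have Ahlfors regular boundary, and have $\nu\in\mathrm{VMO}$.

The converse in [HMT] assumes Ahlfors regularity and a two-sided local John condition. It also assumes compactness of the commutators of $\nu$ with the Riesz transforms, in addition to that of $K$. Quantitative versions, with a logarithmic-type loss in the bound for $K$, are in [M+]. Semmes [Se] earlier treated the full Cauchy–Clifford operator. For Ahlfors regular boundaries, small oscillation of $\nu$ implies flatness [B+].

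**On the energy space** (see [KPS]). For planar Jordan domains, conformal mapping gives complete answers. Compactness corresponds to asymptotically conformal curves [Sh]. The Hilbert–Schmidt class corresponds to Weil–Petersson curves [TT], which Bishop [Bi] characterized by $\beta$-numbers.

For $d\ge3$ I know of no previous characterization of compactness or of any rate of eigenvalue decay. In $\mathbb R^3$, Miyanishi [Mi] proved the Weyl law $|\lambda_k|\sim ck^{-1/2}$ for $C^{2,\alpha}$ surfaces. Fukushima, Kang and Miyanishi [FKM] proved $|\lambda_k|=o(k^{-\alpha/2+\epsilon})$ for $C^{1,\alpha}$ surfaces. They asked whether $O(k^{-\alpha/2})$ holds and whether the exponent is optimal.

### 1.2. Definitions

Throughout, $E\subset\mathbb R^d$ is measurable, and $E$ and $E^c$ have positive measure. Put $J=1_E-1_{E^c}$ and
$$\Gamma=\{x:\ 0<|E\cap B(x,r)|<|B(x,r)|\text{ for all }r>0\}.$$
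Then $\mathbb R^d\setminus\Gamma$ is the disjoint union of two open sets $\Omega_\pm$, with $J=\pm1$ a.e. on $\Omega_\pm$. For $f$ Lipschitz with compact support, define, in the spirit of Král [Kr], the continuous function
$$Kf(x)=\frac1{2\omega}\int J(y)\frac{\nabla f(y)\cdot(y-x)}{|y-x|^d}\,dy.\tag{2}$$

**Flatness.** Let $x\in\Gamma$. A unit vector $e$ is a *$\gamma$-normal* for $B(x,r)$ if
$$\{y\in B(x,r):\ \mp(y-x)\cdot e>\gamma r\}\subset\Omega_\pm .$$
Let $\beta(x,r)\in[0,1]$ be the least $\gamma$ for which one exists, and let $e(x,r)$ be such a normal. For $0<R\le\infty$ put $\beta^*(R)=\sup_{x\in\Gamma,\,r\le R}\beta(x,r)$. *Vanishing Reifenberg flatness* means $\beta^*(0+)=0$.

**The $L^p$ setting.** Suppose $E$ has locally finite perimeter, and let $\sigma$ be surface measure on the reduced boundary $\partial^*E$. Its support is $\Gamma$. At points of $\partial^*E$ the set $E$ has density $1/2$, so Gauss–Green shows that (2) equals (1) there, with smooth radial truncations. Write $\nu_B=\operatorname{avg}_B\nu$ for the $\sigma$-average, and
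$$\operatorname{osc}(R)=\sup_{x\in\Gamma,\,r\le R}\operatorname{avg}_{B(x,r)}|\nu-\nu_{B(x,r)}|.$$
Let $\|K\|_p$ and $\|K\|_{\mathrm{ess},p}$ be the norm and essential norm on $L^p(\sigma)$. Both are $\infty$ if $K$ has no bounded extension.

**The energy space.** Let $d\ge3$, and let $\dot H^1$ be the completion of $C_c^\infty$ for $\langle u,v\rangle=\int\nabla u\cdot\nabla v$. Let $\mathcal H$ be the orthogonal complement of $C_c^\infty(\mathbb R^d\setminus\Gamma)$, that is, the functions harmonic off $\Gamma$. Let $P$ be the projection onto $\mathcal H$. Poincaré's form
$$\langle\mathbf Ku,v\rangle=\tfrac12\int_{E^c}\nabla u\cdot\nabla v-\tfrac12\int_E\nabla u\cdot\nabla v$$
defines a self-adjoint operator $\mathbf K$ on $\mathcal H$ with $\|\mathbf K\|\le1/2$.

Call a compactly supported finite signed measure $\mu$ on $\Gamma$ *admissible* if its Newtonian potential $U^\mu$ is in $\dot H^1$, and hence in $\mathcal H$. Then
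$$\int Kf\,d\mu=-\tfrac12\int J\,\nabla f\cdot\nabla U^\mu=\langle\mathbf KPf,U^\mu\rangle.\tag{3}$$
The first equality is Fubini's theorem. The second holds because $J\nabla w=\nabla(Jw)$ for $w\in C_c^\infty(\mathbb R^d\setminus\Gamma)$, so $f-Pf$ contributes nothing. For a bounded Lipschitz domain, the trace therefore identifies $\mathbf K$ with $K$ on $H^{1/2}(\Gamma)$.

### 1.3. New results

**Theorem A.** *Let $d\ge2$ and $1<p<\infty$. There are $\varepsilon,C>0$, depending only on $d$ and $p$, with the following properties.*

*(i) Let $E$ be a bounded set of finite perimeter. If $\|K\|_{\mathrm{ess},p}<\varepsilon$ or $\operatorname{osc}(0+)<\varepsilon$, then*
$$C^{-1}\operatorname{osc}(0+)\le\|K\|_{\mathrm{ess},p}\le C\operatorname{osc}(0+).$$
*Moreover, $\sigma$ is then Ahlfors regular and $\beta^*(0+)\le C\operatorname{osc}(0+)$. In particular, the following are equivalent:*

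- *$K$ is compact on $L^p(\sigma)$;*
- *$\operatorname{osc}(0+)=0$;*
- *$E$ agrees a.e. with a regular SKT domain, not necessarily connected.*

*(ii) For sets of locally finite perimeter, the quantitative statements in (i) hold with $\|K\|_p$, $\operatorname{osc}(\infty)$, $\beta^*(\infty)$ in place of $\|K\|_{\mathrm{ess},p}$, $\operatorname{osc}(0+)$, $\beta^*(0+)$.*

**Theorem B.** *Let $d\ge3$. There is $C=C(d)$ such that every measurable $E$ satisfies*
$$C^{-1}\beta^*(\infty)\le\|\mathbf K\|\le C\beta^*(\infty),$$
*and every bounded measurable $E$ satisfies*
$$C^{-1}\beta^*(0+)\le\|\mathbf K\|_{\mathrm{ess}}\le C\beta^*(0+).$$
*In particular, for bounded $E$, $\mathbf K$ is compact if and only if $\Gamma$ is vanishing Reifenberg flat.*

Such boundaries can have infinite area. The hypothesis $d\ge3$ matters, since in the plane Poincaré's form vanishes identically for a disc.

For bounded $E$ and $j\ge0$, choose a maximal $2^{-j}$-separated set $X_j\subset\Gamma$. The balls $B(x,2^{1-j})$, $x\in X_j$, form *generation $j$*. Let $\mathcal B$ be the family of balls of all generations, and write $\beta(B)=\beta(x,r)$ for $B=B(x,r)$.

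**Theorem C.** *Let $d\ge3$, let $E$ be bounded, and suppose $\mathbf K$ is compact. Let $\lambda_k$ be its eigenvalues, with multiplicity, ordered by decreasing modulus. Let $\beta_1\ge\beta_2\ge\cdots$ be the numbers $\beta(B)$, $B\in\mathcal B$. Then for all $N$,*
$$C^{-1}\sum_{k\le N}\beta_k-C_E\ \le\ \sum_{k\le N}|\lambda_k|\ \le\ C\sum_{k\le N}\beta_k+C_E,$$
*where $C=C(d)$ and $C_E$ is independent of $N$.*

By majorization, $\mathbf K$ belongs to the Schatten class $S^q$, $1\le q<\infty$, exactly when $\sum_B\beta(B)^q<\infty$. For $0<a<1$, $|\lambda_k|=O(k^{-a})$ exactly when $\beta_k=O(k^{-a})$.

**Corollary D.** *Let $E$ be a bounded Lipschitz domain in $\mathbb R^{n+1}$, $n\ge2$.*

*(a) $\mathbf K$ is compact with $|\lambda_k|=O(k^{-1/n})$ if and only if $\Gamma$ is locally the graph of $W^{2,n}$ functions.*

*(b) If $\Gamma$ is $C^{1,\alpha}$, $0<\alpha<1$, then $|\lambda_k|=O(k^{-\alpha/n})$. For some $C^{1,\alpha}$ domain, $|\lambda_k|\ge ck^{-\alpha/n}$ for all $k$.*

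Thus a Lipschitz surface in $\mathbb R^3$ has eigenvalues of the Weyl order exactly when its curvature is square integrable. Part (b) answers both three-dimensional questions of [FKM].

**Sources of ideas.** Cancelling a singular kernel by Fourier expansion goes back to Janson [J]; see also Liaw and Treil [LT]. Estimating Poincaré's form by a reflection is Ahlfors's planar method [A]. The use of Bessel sequences in §6 follows Rochberg and Semmes [RS]. The height estimate and good sets in §4.2 are in the spirit of [Se].

Besides textbook facts, we use one result [D, DS].

> **David's theorem.** On an $n$-dimensional uniformly rectifiable set, the maximal singular integral of any odd kernel that is smooth off the origin and homogeneous of degree $-n$ is bounded on $L^q$, $1<q<\infty$. The bound depends on the set only through its uniform rectifiability constants. Ahlfors regular sets with big pieces of Lipschitz graphs, and their bi-Lipschitz images, are uniformly rectifiable.

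**Conventions.** Except in §7, implicit constants depend only on $d$ and the exponents. Complex functions are handled by taking real and imaginary parts. We fix $\rho=2^{-4d-5}$, and then a sufficiently small $\delta_0=\delta_0(d)>0$.

## 2. Preliminaries

Let $e$ be a $\gamma$-normal for $B(x,r)$.

- **(F1)** If $y\in\Gamma$ and $B(y,t)\subset B(x,r)$, then $e$ is a $(2\gamma r/t)$-normal for $B(y,t)$.
- **(F2)** Any other $\gamma$-normal $e'$ satisfies $|e-e'|\le4\gamma$. Otherwise $x+\frac r2\frac{e'-e}{|e'-e|}$ would lie in both $\Omega_+$ and $\Omega_-$.
- **(F3)** If $\gamma<1/2$, every point of $(x+e^\perp)\cap B(x,r/2)$ is within $\gamma r$ of $\Gamma$. Indeed, a segment from $\Omega_+$ to $\Omega_-$ meets $\Gamma$.

If $\beta^*(R)\le\delta_0$, then $\Gamma$ has no density points, so $|\Gamma|=0$. If $E$ also has locally finite perimeter, the relative isoperimetric inequality gives
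$$\sigma(B(x,r))\gtrsim r^n\qquad(x\in\Gamma,\ r\le R).\tag{4}$$

The next lemma converts mean flatness into uniform flatness. Write $y=(y',y_d)$ and $D=\{z\in\mathbb R^n:|z|<3\}$.

**Lemma 1.** *Suppose $0\in\Gamma$ and $e_d$ is a $(\rho/200)$-normal for $B(0,8)$. Let $h$ be measurable on $D$, with $h(z)$ between the least and greatest heights of $\Gamma\cap(\{z\}\times[-1,1])$. Let $\ell$ be affine with $|\nabla\ell|\le1/10$, and put*
$$H=C\int_D|h-\ell|+4\rho\sup_{y\in\Gamma\cap B(0,1)}\beta(y,\rho),$$
*with a suitable $C=C(d)$. Then $|y_d-\nabla\ell\cdot y'|\le H$ on $\Gamma\cap B(0,1)$, and $\beta(0,1)\le H$.*

*Proof.* Let $y\in\Gamma\cap B(0,1)$. By (F1) and (F2), $|e(y,\rho)-e_d|\le1/2$. So $y+e(y,\rho)^\perp$ is the graph of an affine function $\ell_y$ with $\ell_y(y')=y_d$.

If $|z-y'|<\rho/2$, then $\Gamma\cap(\{z\}\times[-1,1])\subset B(y,\rho)$. Hence $|h(z)-\ell_y(z)|\le2\rho\beta(y,\rho)$. Averaging $\ell_y-\ell$ over these $z$ gives $|y_d-\ell(y')|\le H/2$. Combining this with the case $y=0$ proves the first claim.

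If $H\ge1/4$, the second claim is immediate. Otherwise let $u$ be the unit vector in the direction $(-\nabla\ell,1)$. The caps $\{\mp y\cdot u>H\}\cap B(0,1)$ are connected, miss $\Gamma$, and contain $\mp e_d/2\in\Omega_\pm$. So $u$ is an $H$-normal. ∎

Both lower bounds for the double layer potential use the following identity, immediate from (2):
$$K\big(|\cdot-x|^df\big)(x)=\frac1\omega\int_E\operatorname{div}_y\big((y-x)f(y)\big)\,dy.\tag{5}$$

We use two local norms. Let $\kappa_p(R)$ and $\kappa_{\mathcal H}(R)$ be the least constants such that
$$\|Kf\|_{L^p(B,\sigma)}\le\kappa_p(R)\|f\|_{L^p(\sigma)},\qquad\Big|\int Kf\,d\mu\Big|\le\kappa_{\mathcal H}(R)\|\nabla f\|_2\|\nabla U^\mu\|_2$$
for all balls $B$ of radius at most $R$, all Lipschitz $f$ supported in $B$, and all admissible $\mu$.

**Lemma 2.** *Let $E$ have locally finite perimeter, and let $B$ be a ball of radius $r\le R$. The operator*
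$$Af(x)=\int_B\nu(y)\cdot(y-x)f(y)\,d\sigma(y)$$
*has norm $\lesssim\kappa_p(R)r^d$ on $L^p(B,\sigma)$. Moreover, some hyperplane $L$ meeting $B$ satisfies*
$$\int_B\operatorname{dist}(x,L)\,d\sigma(x)\lesssim\kappa_p(R)r^d.$$

*Proof.* Take $r=1$. Let $m(z)=|z|^d\chi(z)$, where $\chi\in C_c^\infty$ equals $1$ on $B(0,3)$. Then $m(z)=\int\hat m(\xi)e^{i\xi\cdot z}d\xi$ with $|\hat m(\xi)|\lesssim(1+|\xi|)^{-2d}$, so the integral converges in $C^1$. For $x\in B$ and Lipschitz $f$ supported in $B$, (5) and Gauss–Green give
$$Af(x)=\omega\int\hat m(\xi)\,e^{-i\xi\cdot x}K(e^{i\xi\cdot}f)(x)\,d\xi .$$
Minkowski's inequality proves the norm bound.

The rank of $A$ is at most $d+1$. Using an Auerbach basis of its range, write its kernel as a sum of at most $d+1$ terms $a_i(x)b_i(y)$ with $\|a_i\|_p=1$ and $\|b_i\|_{p'}\le\|A\|$. Hölder's inequality gives
$$\int_B\int_B|\nu(y)\cdot(y-x)|\,d\sigma(x)\,d\sigma(y)\lesssim\|A\|\,\sigma(B).$$
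Take $L=y+\nu(y)^\perp$ for a suitable $y$. If $\sigma(B)=0$, any $L$ will do. ∎

## 3. Smallness forces flatness

**Proposition 3.** *There is $\eta>0$ such that $\beta^*(\eta R)\le\delta_0$ whenever one of the following holds:*

*(a) $\kappa_p(R)\le\eta$; (b) $\operatorname{osc}(R)\le\eta$; (c) $d\ge3$ and $\kappa_{\mathcal H}(R)\le\eta$.*

*In (a) and (b), $E$ is assumed to have locally finite perimeter.*

*Proof.* **Step 1: limits.** Suppose $E_k$ satisfies one fixed hypothesis with $R=k$ and $\eta=1/k$, and $J_k\to J$ weak-* in $L^\infty$. We claim that
$$J=0,\quad\text{or}\quad J=\operatorname{sign}\ell\ \text{ for an affine }\ell\not\equiv0\text{, possibly constant.}\tag{6}$$
In cases (a) and (b) we show that $J$ has the second form on each ball $B$, which suffices.

(a) Lemma 2 gives hyperplanes $L_k$ meeting $B$. Pass to a subsequence with $L_k\to L$. Then $\sigma_k\to0$ on compact subsets of $B\setminus L$. By the Poincaré inequality in $BV$, $J_k$ converges in $L^1_{\rm loc}$ to a constant on each component of $B\setminus L$. That constant must be $\pm1$.

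(b) Gauss–Green gives $|\int_{B(x,r)}\nu\,d\sigma|\lesssim r^n$. Since $|\nu_{B(x,r)}|\ge1-\operatorname{osc}(R)$, we get
$$\sigma(B(x,r))\lesssim r^n\qquad(x\in\Gamma,\ r\le R),\quad\text{if }\operatorname{osc}(R)\le1/2.\tag{7}$$
If $B$ misses $\Gamma_k$ infinitely often, then $J=\pm1$ on $B$. Otherwise $B$ lies in a ball of twice its radius centred on $\Gamma_k$. So $J_k$ is bounded in $BV(B)$, and $\int_B|\nu_k-v_k|\,d\sigma_k\to0$ for some unit vectors $v_k$. Hence $|J|=1$, and $\nabla J$ is a fixed vector times a nonnegative measure on $B$. Thus $J$ is a monotone function of one linear coordinate, as required.

(c) Let $\Sigma$ be the set of points having no neighbourhood on which $J\equiv1$ or $J\equiv-1$. If $\Sigma$ is empty, then $J\equiv\pm1$. Otherwise fix $x\in\Sigma$ and a ball $B$ centred at $x$.

The Newtonian capacities of $\Gamma_k\cap\overline B$ are bounded below for large $k$. If not, along a subsequence there are Lipschitz $v_k\in\dot H^1$, equal to $1$ near $\Gamma_k\cap\overline B$, with $\|\nabla v_k\|_2\to0$. By Sobolev's inequality, $v_k\to0$ in $L^2(B)$. The functions $(1-v_k)J_k$ belong to $H^1(B)$, and their gradients tend to $0$. So $J_k$ converges in $L^2(B)$ to a constant $\pm1$, contradicting $x\in\Sigma$.

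Thus there are probability measures $\mu_k$ on $\Gamma_k\cap\overline B$ with bounded energy. For $f\in C_c^\infty$, the hypothesis gives $\int K_kf\,d\mu_k\to0$. Also $K_kf$ converges locally uniformly to the continuous function defined by (2) with the limit $J$. Shrinking $B$, we obtain
$$0=\int J(y)\frac{\nabla f(y)\cdot(y-x)}{|y-x|^d}\,dy=\int_{S^n}\int_0^\infty J(x+t\theta)\,\partial_t[f(x+t\theta)]\,dt\,d\theta .$$
Taking $f$ supported away from $x$ shows that $J$ is invariant under dilations about $x$. Taking $f(x)\ne0$ then shows that its spherical mean about $x$ is zero.

Composing dilations about different points of $\Sigma$ shows that $J$ is invariant under translations parallel to the affine hull $V$ of $\Sigma$. If $V=\mathbb R^d$, then $J$ is constant, hence $0$. Otherwise $J=\pm1$ on each component of $V^c$. The zero mean forces $V$ to be a hyperplane, with opposite signs on its two sides. This proves (6).

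**Step 2: flatness.** Suppose the proposition fails. After rescaling, there are $E_k$ as in Step 1 with $0\in\Gamma_k$ and $\beta_{E_k}(0,1)>\delta_0$. Step 1 also applies to every subsequential limit of $J_k(x_k+t_k\,\cdot)$ with $t_k\le1$. Let $a_k(x,t)$ be the mean of $J_k$ on $B(x,t)$. We claim that
$$\sup\{|a_k(x,t)|:x\in\Gamma_k,\ t\le1\}\to0.\tag{8}$$

Fix $0<a<1$. Suppose that, for infinitely many $k$, some density point $x_k$ of $E_k$ has $a_k(x_k,t)\le-a$ for some $t\le1$. Let $t_k>0$ be the least such $t$. A limit of $J_k(x_k+t_k\,\cdot)$ has mean $-a$ on $B(0,1)$, and mean at least $-a$ on all smaller concentric balls. By (6) it is $\operatorname{sign}\ell$ with $\ell(0)<0$. Its mean on small balls is then $-1$, a contradiction.

The same argument applies to $E_k^c$. Every point of $\Gamma_k$ is a limit of density points of each of these two sets, so (8) follows.

Pass to a subsequence with $J_k\to J$. We next exclude $J=0$. For a bounded function $F$ put
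$$Q(F)=\big|\operatorname{avg}_{B(0,1)}F\big|+\big|\operatorname{avg}_{B(0,1)}yF(y)\big|,$$
with Lebesgue averages. By compactness, $Q(\operatorname{sign}\ell)\ge c_0$ for all affine $\ell\not\equiv0$, where $0<c_0\le1$. Choose density points $x_k\to0$ of $E_k$. The continuous function $t\mapsto Q(J_k(x_k+t\,\cdot))$ tends to $1$ as $t\to0$. If $J=0$, its value at $t=1$ tends to $0$ as $k\to\infty$, so it equals $c_0/2$ at some $t_k<1$. The corresponding limit has $Q=c_0/2$, contradicting (6).

By (6) and (8), $J=-\operatorname{sign}(y\cdot e)$ for a unit vector $e$. By (8) again, limits of points of $\Gamma_k$ lie in $e^\perp$. So for large $k$ the caps $\{\mp y\cdot e>\delta_0\}\cap B(0,1)$ miss $\Gamma_k$, and weak convergence shows that $J_k=\pm1$ on them. This contradicts $\beta_{E_k}(0,1)>\delta_0$. ∎

We decrease $\eta$ below whenever necessary.

## 4. Proof of Theorem A

### 4.1. The operator controls the normal

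**Proposition 4.** *If $\kappa:=\kappa_p(R)\le\eta$, then $\operatorname{osc}(\eta R/2)\lesssim\kappa$.*

*Proof.* By Proposition 3, $\beta^*(\eta R)\le\delta_0$. Let $\pi_u$ denote projection onto $u^\perp$. We first show that for $x\in\Gamma$ and $r\le\eta R$ there is a unit vector $u=u(x,r)$ with
$$|u-e(x,r)|\le\tfrac1{10},\qquad\int_{B(x,r)}|\pi_u\nu|^{p'}d\sigma\lesssim\kappa^{p'}r^n.\tag{9}$$

Normalize $x=0$, $r=1$, $e(x,r)=e_d$. Let $B_0=B(0,\tau)$ and $B_i=B(e_i/2,\tau)$ for $1\le i\le n$, where $\tau=\tau(d)$ is small and $\delta_0\ll\tau$. The relative isoperimetric inequality gives $\sigma(B_i)\gtrsim1$. So $g_i=1_{B_i}/\sigma(B_i)$ has $\|g_i\|_{p'}\lesssim1$.

Let $b_i$ be the barycentre of $g_i\,d\sigma$. Then $A^*(g_0-g_i)=\nu\cdot(b_i-b_0)$, and by Lemma 2 this has $L^{p'}$ norm $\lesssim\kappa$ on $B(0,1)$. Since $|b_i-b_0-e_i/2|\le2\tau$, the upward unit normal $u$ to these $n$ vectors satisfies (9).

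It remains to control the sign of $\nu\cdot u$. Fix a radial $0\le\varphi\in C_c^\infty(B(0,1))$ with integral $1$ over $\mathbb R^n\times\{0\}$. Put
$$N(y,t)=t^{-n}\int\varphi\Big(\frac{z-y}t\Big)\nu(z)\,d\sigma(z)=t^{-d}\int_E(\nabla\varphi)\Big(\frac{z-y}t\Big)dz.$$
This is continuous in $t$. Comparison with a half-space shows that
$$N(y,t)=e+O(\gamma)\quad\text{if $e$ is a $\gamma$-normal for }B(y,t).\tag{10}$$
By De Giorgi's blow-up theorem, $N(y,t)\to\nu(y)$ as $t\to0$ for $y\in\partial^*E$.

Let $u=u(x,r)$ and $Z=\{y\in\partial^*E\cap B(x,r/2):\nu(y)\cdot u<0\}$. For $y\in Z$, (F1) and (10) give $N(y,r/2)\cdot u>0$. Hence $N(y,t)\cdot u=0$ for some $t<r/2$. The vector $u'=u(y,t)$ then has $|u\cdot u'|\le1/2$, so $|\pi_u\nu|^2+|\pi_{u'}\nu|^2\ge1/2$. Applying (9) at $(y,t)$ gives
$$\sigma(B(y,t))\le C\int_{B(y,t)}|\pi_u\nu|^{p'}d\sigma+C\kappa^{p'}t^n .$$
By (4), the last term can be absorbed. Besicovitch's covering theorem and (9) now give $\sigma(Z)\lesssim\kappa^{p'}r^n$.

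On $B(x,r/2)\setminus Z$ we have $|\nu-u|\le\sqrt2\,|\pi_u\nu|$. Using (4) again, $\operatorname{avg}_{B(x,r/2)}|\nu-u|^{p'}\lesssim\kappa^{p'}$. ∎

### 4.2. The normal controls the operator

**Proposition 5.** *Suppose $\operatorname{osc}(R)\le\delta$, where $0<\delta\le\eta$. Then $\beta^*(cR)+\kappa_p(cR)\lesssim\delta$ for some $c=c(d,p)>0$.*

*Proof.* By Proposition 3, (4) and (7), we have $\beta^*(\eta R)\le\delta_0$ and $\sigma(B(x,r))\approx r^n$ for $x\in\Gamma$, $r\le\eta R$. In Steps 2–4 all radii are at most a small multiple of $\eta R$. At those scales the maximal theorem, the John–Nirenberg inequality and the local Fefferman–Stein inequality hold with uniform constants.

**Step 1: heights.** Let $x\in\Gamma$ and $r\le\eta R/8$. Normalize $x=0$, $r=1$, with $e_d$ the direction of $\nu_{B(0,8)}$. Then $\int_{B(0,8)}|\nu-e_d|\,d\sigma\lesssim\delta$. So $N(0,8)$ is a positive multiple of $e_d$, up to $O(\delta)$. By (10), $e_d$ is a $C(\delta_0+\delta)$-normal for $B(0,8)$.

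For $z\in D$ put $h(z)=|\{t\in(-1,1):(z,t)\in\Omega_+\}|-1$. For $\psi\in C_c^1(D)$ and $i\le n$, Gauss–Green gives
$$\int_Dh\,\partial_i\psi=\int_{D\times(-1,1)}\psi(y')\nu_i\,d\sigma .$$
So $h$ has total variation $\lesssim\delta$, and $\int_D|h-\ell|\lesssim\delta$ for a constant $\ell$.

Lemma 1 gives $\beta(x,r)\le C\delta+\frac12\beta^*(\eta R/8)$. Taking the supremum yields $\beta^*(\eta R/8)\lesssim\delta$. The first claim of Lemma 1 then gives
$$|(y-x)\cdot\nu_{B(x,r)}|\lesssim\delta r\qquad(y\in\Gamma\cap B(x,r)).\tag{11}$$

**Step 2: singular integrals.** Let $\Delta=B(z,r)$ with $z\in\Gamma$. Put $\psi(y)=y\cdot\nu_\Delta$ and
$$m(x)=\delta+\sup_{t\le6r}|\nu_{B(x,t)}-\nu_\Delta|\qquad(x\in\Gamma\cap\Delta).$$
By (11), John–Nirenberg and the maximal theorem,
$$|\psi(x)-\psi(y)|\lesssim m(x)|x-y|\quad(y\in\Gamma\cap2\Delta),\qquad\operatorname{avg}_\Delta m^q\lesssim\delta^q\quad(q<\infty).\tag{12}$$
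In particular, half of $\Gamma\cap\Delta$, in measure, lies on a $1$-Lipschitz graph.

For a Lipschitz function $a$ on $\mathbb R^d$ put
$$T_af(x)=\sup_{t>0}\Big|\int_{|x-y|>t}\frac{a(y)-a(x)}{|x-y|^d}f(y)\,d\sigma(y)\Big|.$$
On any ball $B$ centred on $\Gamma$ at the scales considered,
$$\|T_a(1_Bf)\|_{L^q(B)}\lesssim\operatorname{Lip}(a)\|f\|_{L^q(B)}\qquad(1<q<\infty).\tag{13}$$
To see this, adjoin to $\Gamma\cap B$ the sphere $\partial B$ and a hyperplane through its centre. The resulting set is Ahlfors regular and has big pieces of Lipschitz graphs at all scales, with uniform constants. Assume $\operatorname{Lip}(a)=1$, and lift the set by $x\mapsto(x,a(x))$. Apply David's theorem to the kernel $(w,s)\mapsto s|w|^{-d}\chi(s/|w|)$, where $\chi\in C_c^\infty(\mathbb R)$ is even and equals $1$ on $[-1,1]$. The change of truncation costs only a maximal function.

**Step 3: the local part.** Fix $1<s<p$, and let $K_*$ be the maximal truncation of (1). We claim that for $f$ supported in $2\Delta$,
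$$\operatorname{avg}_\Delta K_*f\lesssim\delta\,(\operatorname{avg}_{2\Delta}|f|^s)^{1/s}.\tag{14}$$
Write $\nu=(\nu-\nu_\Delta)+\nu_\Delta$. For the first part, use (13) with $a$ a coordinate function and $1<q<s$, followed by Hölder and John–Nirenberg. The second part is $\omega^{-1}T_\psi f$.

For $j\ge0$ let $G_j=\{x\in\Gamma\cap\Delta:m(x)\le2^j\delta\}$, and put $G_{-1}=\emptyset$. If $G_j\ne\emptyset$, then by (12), $\psi|_{G_j}$ has a $C2^j\delta$-Lipschitz extension $\psi_j$, and
$$|\psi-\psi_j|\lesssim2^j\delta\operatorname{dist}(\cdot,G_j)\quad\text{on }\Gamma\cap2\Delta.$$
Hence, for $x\in G_j$,
$$T_\psi f(x)\le T_{\psi_j}f(x)+C2^j\delta\int\frac{\operatorname{dist}(y,G_j)}{|x-y|^{n+1}}|f(y)|\,d\sigma(y).$$
The last integral operator is bounded from $L^s$ to $L^s(G_j)$, because its adjoint is dominated by the maximal function. Thus $\|T_\psi f\|_{L^s(G_j)}\lesssim2^j\delta\|f\|_s$.

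By (12), $\sigma(G_j\setminus G_{j-1})\lesssim2^{-2js'}\sigma(\Delta)$. Apply Hölder's inequality on each $G_j\setminus G_{j-1}$ and sum in $j$ to obtain (14).

**Step 4: conclusion.** Let $k(x,y)$ be the kernel in (1). For $x\in\Gamma\cap\Delta$ and $y\in\partial^*E\cap(2^{j+1}\Delta\setminus2^j\Delta)$, $j\ge1$, estimate (11) gives
$$\begin{aligned}|k(x,y)-k(z,y)|&\lesssim\frac{|\nu(y)\cdot(x-z)|+2^{-j}|\nu(y)\cdot(y-z)|}{(2^jr)^d}\\&\lesssim2^{-j}\,\frac{|\nu(y)-\nu_{2^{j+1}\Delta}|+j\delta}{(2^jr)^n}.\end{aligned}$$

Let $f$ be Lipschitz and supported in a ball $B_0$ centred on $\Gamma$, of radius at most $2cR$. Put $M_sf=(M|f|^s)^{1/s}$, where $M$ is the maximal operator at the scales considered. The last estimate, John–Nirenberg and (14) show that
$$\operatorname{avg}_\Delta|Kf-\operatorname{avg}_\Delta Kf|\lesssim\delta\inf_{\Gamma\cap\Delta}M_sf$$
for every $\Delta$ contained in a fixed multiple of $B_0$. Also (14) bounds $\operatorname{avg}_{B_0}|Kf|$. The local Fefferman–Stein inequality yields $\|Kf\|_{L^p(B_0)}\lesssim\delta\|f\|_p$. Every ball of radius at most $cR$ that meets $\Gamma$ lies in such a $B_0$. ∎

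### 4.3. End of the proof

Part (ii) follows from Propositions 4 and 5 with $R=\infty$. For (i), it suffices to let $R\to0$ and use
$$\kappa_p(0+)\le\|K\|_{\mathrm{ess},p}\lesssim\kappa_p(0+).$$

The first inequality holds because $\sigma$ is finite and non-atomic. Thus $\|1_BT\|\to0$ for every compact $T$, uniformly as the radius of $B$ tends to $0$.

For the second, take a smooth partition of unity $\varphi_i$ near $\Gamma$, subordinate to balls $B_i$ of radius $R/2$ whose doubles have bounded overlap. The operator $f\mapsto\sum_i1_{2B_i}K(\varphi_if)$ has norm $\lesssim\kappa_p(R)$. It differs from $K$ by an operator with bounded kernel, which is compact. ∎

## 5. Upper bounds on the energy space

From now on $d\ge3$. Write $t_y=\operatorname{dist}(y,\Gamma)$, and let $\hat y$ be a nearest point of $\Gamma$.

**Lemma 6.** *Suppose $\beta^*(R)\le\delta_0$. There is a measurable function $b$, vanishing outside $\{0<t_y<R/200\}$, with $0\le b(y)\lesssim\beta(\hat y,100t_y)$, such that*
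$$\int_{\Omega_\mp}|\nabla Pf|^2\le\int_{\Omega_\pm}(1+b)|\nabla f|^2\qquad\text{for all }f\in C_c^\infty(\{t_y<R/200\}).$$

*Proof.* Take a Whitney partition of unity $\varphi_i$ on $\mathbb R^d\setminus\Gamma$, with $\operatorname{supp}\varphi_i\subset B(y_i,t_{y_i}/10)$. Let $S_i$ be reflection in the hyperplane through $\hat y_i$ with normal $e(\hat y_i,t_{y_i})$. Put $\Phi=\sum_i\varphi_iS_i$.

Fix $y$ with $0<t:=t_y\le R/100$, and put $\gamma=\beta(\hat y,100t)$. Let $S$ be reflection in $L=\hat y+e(\hat y,100t)^\perp$. By (F1) and (F2),
$$t^{-1}|\Phi(z)-S(z)|+|D\Phi(z)-DS|\lesssim\gamma\quad\text{if }|z-y|\le10t,\ \ t/2\le t_z\le2t.\tag{15}$$
By (F3), $t_z=\operatorname{dist}(z,L)+O(\gamma t)$ on $B(\hat y,50t)$. Hence $y$ and $\Phi(y)$ lie in different sets $\Omega_\pm$, and
$$t_{\Phi(y)}=(1+O(\delta_0))\,t_y,\qquad|\Phi(y)-y|\le3t_y .$$

The map $\Phi$ is injective on $\{0<t_y\le R/100\}$. Indeed, if $\Phi(z)=\Phi(y)$, the last display shows that (15) applies to $z$. So $|z-y|=|Sz-Sy|\lesssim\delta_0t$. The derivative bound in (15), on the segment from $y$ to $z$, then gives $z=y$.

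Define $g=f\circ\Phi$ on $\Omega_-\cap\{t_y<R/100\}$, $g=0$ on the rest of $\Omega_-$, and $g=f$ off $\Omega_-$. Then $g-f$ is Lipschitz, compactly supported and zero on $\Gamma$. So $g-Pf$ lies in the closure of $C_c^\infty(\mathbb R^d\setminus\Gamma)$. Since $Pf$ is harmonic in $\Omega_-$, it follows that $\int_{\Omega_-}\nabla Pf\cdot\nabla(g-Pf)=0$. Therefore
$$\int_{\Omega_-}|\nabla Pf|^2\le\int_{\Omega_-}|\nabla g|^2 .$$
Now change variables by $y=\Phi(z)$. By (15), $\|D\Phi(z)\|^2/|\det D\Phi(z)|\le1+C\beta(\hat y,100t_y)$. The other inequality is symmetric. ∎

**Upper bounds in Theorem B.** Since $\|\mathbf K\|\le1/2$, we may assume that the relevant value of $\beta^*$ is less than $\delta_0$. If $R=\infty$, letting $f\to u\in\mathcal H$ in Lemma 6 gives $\|\mathbf K\|\lesssim\beta^*(\infty)$.

Now let $E$ be bounded, $R\le1$, and $\beta^*(R)\le\delta_0$. Choose $\zeta\in C_c^\infty(\{t_y<R/200\})$ with $0\le\zeta\le1$ and $\zeta=1$ near $\Gamma$. Then $P(\zeta f)=Pf$ for $f\in C_c^\infty$. Apply Lemma 6 to $\zeta f$ and let $f\to u\in\mathcal H$. This gives
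$$|\langle\mathbf Ku,u\rangle|\le\int b|\nabla u|^2+C_\zeta\int_{\operatorname{supp}\nabla\zeta}(|u|^2+|\nabla u|^2).\tag{16}$$

For orthonormal $u_k\in\mathcal H$, the mean value property and the Sobolev and Bessel inequalities give
$$\sum_k|\nabla u_k(y)|^2\lesssim t_y^{-d},\qquad\sum_k|u_k(y)|^2\lesssim t_y^{2-d}.\tag{17}$$
So the last quadratic form in (16) is of trace class. Hence $\|\mathbf K\|_{\mathrm{ess}}\le\sup b\lesssim\beta^*(R)$. Let $R\to0$.

**Upper bound in Theorem C.** Assume $\beta^*(0+)=0$; §6 shows independently that this follows from compactness. For $B\in\mathcal B$ of radius $r$, put
$$V(B)=\{y\in B:t_y\ge r/400\}.$$
These sets have bounded overlap. By (F1), $b\lesssim\sum_B\beta(B)1_{V(B)}$.

Let $u_1,\dots,u_N$ be the first $N$ orthonormal eigenvectors, and put $m_B=\sum_{k\le N}\int_{V(B)}|\nabla u_k|^2$. Then $m_B\lesssim1$ by (17), and $\sum_Bm_B\lesssim N$. By (16),
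$$\sum_{k\le N}|\lambda_k|\le C\sum_B\beta(B)m_B+C_E\le C\sum_{k\le N}\beta_k+C_E .$$

## 6. Lower bounds on the energy space

Let $x\in\Gamma$ with $\beta(x,8r)\le\delta_0$. Normalize $x=0$, $r=1$, $e(x,8r)=e_d$. For $z\in D$, let $s(z)=(z,h(z))$ be the lowest point of $\Gamma\cap(\{z\}\times[-1,1])$. The function $h$ is lower semicontinuous, and $|h|\le8\delta_0$. Define
$$\mathcal D(x,r)=\sup_{f,g}\Big|\int_DKf(s(z))\,g(z)\,dz\Big|,$$
where $f$ is $1$-Lipschitz and supported in $B(0,8)$, $|g|\le1$, and $\int_Dg=0$. The cancellation of $g$ is needed for Theorem C.

For such $g$, integration along vertical segments and Poincaré's inequality on $D\times(-1,1)$ give
$$\Big|\int_Dv(s(z))\,g(z)\,dz\Big|\lesssim\int_{B(0,8)}|\nabla v|\qquad(v\in C_c^\infty).\tag{18}$$
So the image of $g\,dz$ under $s$ is admissible, with energy $\lesssim1$. Hence
$$\mathcal D(x,r)\lesssim\kappa_{\mathcal H}(8r).\tag{19}$$

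**Lemma 7.** *If $\beta(x,8r)\le\delta_0$, then*
$$\beta(x,r)\le C\mathcal D(x,r)+4\rho\sup_{y\in\Gamma\cap B(x,r)}\beta(y,\rho r).$$

*Proof.* Normalize as above and write $\mathcal D=\mathcal D(x,r)$. Let $\mathcal Z$ be the space of bounded functions on $D$ orthogonal to all affine functions. We prove
$$\Big|\int_Dhg\Big|\lesssim\mathcal D\qquad(g\in\mathcal Z,\ |g|\le1).\tag{20}$$
By duality, (20) gives $\int_D|h-\ell|\lesssim\mathcal D$, where $\ell$ is the $L^2(D)$ projection of $h$ onto affine functions. Since $|\nabla\ell|\lesssim\delta_0$, Lemma 1 then finishes the proof.

*Setup.* Put $y_1=5e_1$, $y_2=-5e_1$, and
$$\Lambda_y(G)=\int_D|y-s(z)|^dG(z)\,dz.$$
The two functions $|y_i-(z,0)|^d$ are linearly independent modulo affine functions on $D$. Indeed, along the $e_1$-axis their second derivatives are multiples of $(5\mp z_1)^{d-2}$, which are independent because $d\ge3$.

So there are $g_1,g_2\in\mathcal Z$, depending only on $d$, with $\int_D|y_i-(z,0)|^dg_j\,dz=\delta_{ij}$. Choose $\tau=\tau(d)<1/2$ small, with $\delta_0\ll\tau$. For $y\in B(y_1,\tau)$ and $w\in B(y_2,\tau)$, the matrix with rows $(\Lambda_yg_j)_j$ and $(\Lambda_wg_j)_j$ is then close to the identity.

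Let $\mathcal L(\varphi)=\int_E\partial_d\varphi$. A subscript on $\mathcal L$ indicates the variable in which it acts. For $\varphi$ supported in $B(0,6)$ we have $|\mathcal L(\varphi)|\lesssim\|\varphi\|_{C^1}$. Fix $\varphi_i\in C_c^\infty(B(y_i,\tau))$ with $\int\varphi_i(z,0)\,dz=1$. Then $\mathcal L(\varphi_i)=1+O(\delta_0)\ge1/2$.

*Claim.* Suppose $y\mapsto G_y\in\mathcal Z$ is smooth on $B(y_i,\tau)$, its derivatives of order at most $d+2$ are $O(1)$ in $L^\infty(D)$, and $\Lambda_y(G_y)=0$. Then
$$\Big|\mathcal L_y\Big(\varphi_i(y)\int_DhG_y\Big)\Big|\lesssim\mathcal D.\tag{21}$$

To prove this, put $T(z,y)=\varphi_i(y)|y-s(z)|^dG_y(z)$. Since $G_y\in\mathcal Z$,
$$\int_D(y-s(z))\,G_y(z)\,dz=-e_d\int_DhG_y.$$
Hence (5) gives
$$\int_DK\big(T(z,\cdot)\big)(s(z))\,dz=-\frac1\omega\,\mathcal L_y\Big(\varphi_i(y)\int_DhG_y\Big).$$

On the other hand, $T$ is smooth in $y$, because $s(D)\subset B(0,4)$. Write
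$$T(z,y)=\zeta(y)\int\hat T(z,\xi)e^{i\xi\cdot y}d\xi,$$
where $\zeta\in C_c^\infty(B(0,8))$ equals $1$ on $B(0,6)$. We have $|\hat T(z,\xi)|\lesssim(1+|\xi|)^{-d-2}$. Also $\int_D\hat T(z,\xi)\,dz=0$, because $\Lambda_y(G_y)=0$. The definition of $\mathcal D$ therefore gives
$$\Big|\int_DK\big(T(z,\cdot)\big)(s(z))\,dz\Big|\lesssim\mathcal D\int(1+|\xi|)^{-d-1}d\xi.$$
This proves the claim.

*Proof of (20).* Given $g$, let $G_{y,w}$ be the linear combination of $g_1,g_2$ determined by
$$\Lambda_y(G_{y,w})=0,\qquad\Lambda_w(g-G_{y,w})=0 .$$
It is smooth in $(y,w)$, with uniform bounds. Splitting $g=G_{y,w}+(g-G_{y,w})$ gives
$$\begin{aligned}\mathcal L(\varphi_1)\mathcal L(\varphi_2)\int_Dhg={}&\mathcal L_w\Big[\varphi_2(w)\,\mathcal L_y\Big(\varphi_1(y)\int_DhG_{y,w}\Big)\Big]\\&+\mathcal L_y\Big[\varphi_1(y)\,\mathcal L_w\Big(\varphi_2(w)\int_Dh(g-G_{y,w})\Big)\Big].\end{aligned}$$
The claim applies in the variable $y$ to $G_{y,w}$ and to its first derivatives in $w$. So the first square bracket has $C^1$ norm $\lesssim\mathcal D$. The second is treated symmetrically. This proves (20). ∎

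**Lower bounds in Theorem B.** By (3), $\kappa_{\mathcal H}(\infty)\le\|\mathbf K\|$. Also $\kappa_{\mathcal H}(0+)\le\|\mathbf K\|_{\mathrm{ess}}$, because unit vectors of $\dot H^1$ supported in balls of shrinking radii tend weakly to $0$.

Suppose $\kappa_{\mathcal H}(R)\le\eta$. Proposition 3, Lemma 7 and (19) give
$$\beta^*(\eta R/8)\le C\kappa_{\mathcal H}(R)+\tfrac12\beta^*(\eta R/8).$$
Thus $\beta^*(\eta R/8)\lesssim\kappa_{\mathcal H}(R)$. This also holds when $\kappa_{\mathcal H}(R)>\eta$, since $\beta^*\le1$. Taking $R=\infty$, or letting $R\to0$, completes the proof of Theorem B. ∎

**Lower bound in Theorem C.** By Theorem B, $\beta^*(0+)=0$. Discard finitely many generations, at the cost of an additive constant $C_E$, so that $\beta^*(8r)\le\delta_0$ for every remaining radius $r$. For a nonnegative function $a$ on the remaining balls, let $S_N(a)$ be the supremum of its sums over $N$ distinct balls.

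Let $B$ have radius $r$. For $y\in\Gamma\cap B$, the ball $B(y,\rho r)$ lies in some $B'\in\mathcal B$ of radius $2\rho r$. By (F1), $\beta(y,\rho r)\le4\beta(B')$. So Lemma 7 gives one such $B'$, meeting $B$, with
$$\beta(B)\le C\mathcal D(B)+16\rho\,\beta(B').$$
The map $B\mapsto B'$ is at most $9^d$-to-one, and $16\rho\,9^d\le1/2$. Since $S_N(\beta)$ is finite, we obtain
$$S_N(\beta)\lesssim S_N(\mathcal D).\tag{22}$$

For each $B$, choose $f,g$ attaining at least half of $\mathcal D(B)$. Let $f_B$ and $\mu_B$ be the function $f$ and the image of $g\,dz$ under $s$, both transported back to the original coordinates. Put
$$u_B=r^{1-d/2}Pf_B,\qquad w_B=r^{d/2-1}U^{\mu_B}.$$
By (3), $\mathcal D(B)\le2|\langle\mathbf Ku_B,w_B\rangle|$. For $v\in\mathcal H$, the bound $|\nabla f_B|\le1/r$ and (18) give
$$|\langle u_B,v\rangle|^2+|\langle w_B,v\rangle|^2\lesssim r^{-d}\Big(\int_{8B}|\nabla v|\Big)^2\lesssim\int_{V(B)}(M|\nabla v|)^2.$$
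Here $M$ is the Euclidean maximal operator, and we used $|V(B)|\gtrsim r^d$, which follows from flatness.

The sets $V(B)$ have bounded overlap, so $(u_B)$ and $(w_B)$ are Bessel sequences with dimensional constants. For any $N$ distinct balls, the synthesis operators $U,W:\ell^2_N\to\mathcal H$ therefore have norm $\lesssim1$. Summing over these balls,
$$\sum_B|\langle\mathbf Ku_B,w_B\rangle|\le\|W^*\mathbf KU\|_{S^1}\lesssim\sum_{k\le N}|\lambda_k|.$$
Together with (22), this completes the proof of Theorem C. ∎

## 7. Proof of Corollary D

Constants now depend on the domain. In a boundary chart with Lipschitz graph function $h$, put
$$\gamma(z,r)=r^{-1}\inf_{\ell\text{ affine}}\ \sup_{|w-z|<r}|h(w)-\ell(w)|.$$
For $x=(z,h(z))$ and small $r$, we have $\gamma(z,cr)\lesssim\beta(x,r)\lesssim\gamma(z,r)$. Generation $j$ contains $\approx2^{jn}$ balls. By Theorems B and C, it suffices to estimate the numbers $\beta_k$.

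**(a)** Suppose $h\in W^{2,n}$ in each chart, and fix $n/2<s<n$. Sobolev's inequality gives
$$\gamma(z,r)\lesssim r\big(\operatorname{avg}_{B(z,r)}|\nabla^2h|^s\big)^{1/s}.$$
The function $G=(M|\nabla^2h|^s)^{1/s}$ is in $L^n$. The number of small balls in the chart with $\beta(B)>t$ is therefore at most
$$C\sum_j2^{jn}|\{G>ct2^j\}|\lesssim t^{-n}\|G\|_n^n .$$
Hence $\beta_k=O(k^{-1/n})$, and in particular $\beta^*(0+)=0$.

Conversely, suppose $\beta_k=O(k^{-1/n})$. The sum of $\beta(B)^n$ over the first $m$ generations is at most $\sum_{k\le C2^{mn}}C/k\lesssim m$. So the sum over generation $j$ is bounded along a sequence $j\to\infty$.

Let $h_j$ be $h$ mollified at scale $c2^{-j}$. Then $|\nabla^2h_j(z)|\lesssim2^j\gamma(z,c2^{-j})$. By (F1), $\int|\nabla^2h_j|^n$ is locally bounded by a constant times the sum over generation $j$. Since $n>1$, weak compactness gives $h\in W^{2,n}_{\rm loc}$.

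**(b)** If $\Gamma$ is $C^{1,\alpha}$, then $\beta(B)\lesssim2^{-j\alpha}$ in generation $j$. So $\beta_k\lesssim k^{-\alpha/n}$.

For sharpness, let part of $\Gamma$ be the graph of the $C^{1,\alpha}$ function
$$h(z)=\sum_{j\ge1}A^{-j(1+\alpha)}\cos(A^jz_1),$$
with $A$ large. On any ball of radius $10A^{-j}$, the $j$-th term is at uniform distance at least $cA^{-j(1+\alpha)}$ from affine functions. The sum of the other terms is within $C_\alpha A^{\alpha-1}A^{-j(1+\alpha)}$ of an affine function. So $\gamma(z,r)\gtrsim r^\alpha$, and $\beta_k\approx k^{-\alpha/n}$.

Theorem C now gives $\sum_{k\le N}|\lambda_k|\approx N^{1-\alpha/n}$ for large $N$. For a large fixed integer $L$,
$$LN|\lambda_N|\ge\sum_{N<k\le LN}|\lambda_k|\gtrsim N^{1-\alpha/n}.$$
This is the required lower bound. ∎
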